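\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\title{Non-uniqueness of strong solutions for particles\\ in a viscous incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the Vlasov--Navier--Stokes system on $\tor^3$, with or without Cucker--Smale alignment of constant weight, can have uncountably many strong solutions with the same initial data. There is no external force and the fluid starts from rest. The initial distribution function is bounded, small, and has finite moments of all orders below four. Each solution satisfies the energy equality, and its fluid velocity is bounded in $W^{1,q}$ for every finite $q$. In particular, weak--strong uniqueness fails for finite-energy data.
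\end{abstract}

\section{Introduction}

Sprays, and flocks of self-propelled agents immersed in a fluid, are described by a kinetic equation coupled to the equations of hydrodynamics through a drag force. On $\tor^3_x\times\R^3_v$ the model reads
\begin{equation}\label{sys}
\left\{
\begin{array}{rcl}
\partial_t f+v\cdot\nabla_x f+\dv_v[(F_{CS}(f)+u-v)f]&=&0,\\[2pt]
\partial_t u+(u\cdot\nabla)u+\nabla\pi-\dv\tau(Du)&=&\int_{\R^3}(v-u)f\,dv,\\[2pt]
\dv u&=&0.
\end{array}\right.
\end{equation}
Here $\tau$ is the viscous stress and $F_{CS}(f)=\int\psi(|x-y|)(v'-v)f(t,y,v')\,dy\,dv'$ is the alignment force of Cucker and Smale \cite{CS}. A Newtonian stress and $\psi=0$ give the Vlasov--Navier--Stokes system.

For Newtonian fluids, weak solutions were constructed in \cite{BDGM,Bae}, and strong solutions with small data in \cite{Bae2}. Mucha, Peszek and Pokorn\'y \cite{MPP} obtained large solutions with a strong fluid part for shear thickening fluids with growth exponent $p\ge\frac{11}5$. They left uniqueness open. The fluid equation alone is uniquely solvable in their class, but comparing particle trajectories seems to require a bound on $\|\nabla u\|_\infty$, which that class does not give. Local well-posedness for non-Newtonian fluids is studied in \cite{KKK}. For the Vlasov--Navier--Stokes system, Han-Kwan, Miot, Moussa and Moyano proved uniqueness in two dimensions \cite{H2}, using Loeper's method \cite{Loe}, and weak--strong uniqueness in three \cite{H3}. These results use more decay in $v$ than finite energy provides.

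Known examples of non-uniqueness come from the fluid. They involve an unstable singular flow, with a force \cite{Vis,ABC} or with singular data \cite{HWY}. Non-uniqueness for the Vlasov--Navier--Stokes system in a class of weak solutions is the subject of \cite{Li}. To our knowledge, no example was known in which the fluid velocity is a strong solution.

Our goal is to show that the difficulty pointed out in \cite{MPP} is real: \emph{the coupling itself can destroy uniqueness}. Theorem \ref{main} gives uncountably many strong solutions of the unforced Newtonian system, all starting from $u_0=0$ and one bounded $f_0$ of finite energy.

Let us describe the mechanism. It consists of stages $n=n_0,n_0+1,\dots$, where stage $n$ takes place at time about $1/n$ and at length scale $10^{-n}$. In each stage a beam of fast particles converges on a small cell and drives $n^2$ short pulses of a sawtooth shear flow. A cloud of slow particles waits in the cell. It occupies only those trajectories that miss the jumps of the sawtooth. The cloud therefore stays confined, while any small displacement of it is multiplied by at least $c\,3^{n^2}$. Through the fluid, its recoil displaces the cloud of stage $n-1$. This transmission loses only a power of $10^{-n}$, so a perturbation can enter from $n=\infty$, that is, from $t=0$.

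An error cascade from small to large scales is an idea of Lorenz \cite{Lor}. Piecewise linear shears are a familiar source of hyperbolicity, see e.g.\ \cite{ELM}. Fast particles appear in the control theory of Vlasov equations \cite{Gla}, and we design the beams with the inversion formula for the longitudinal ray transform \cite{Sha}.

Section 2 contains the statement. In Section 3 we build a solution with finitely many stages. In Section 4 we prove that it is unstable and pass to the limit. The Appendix collects standard facts on the Stokes operator and on local solvability.

\section{Preliminaries}

From now on $\tau(Du)=2Du$ and $\psi\equiv\kappa\ge0$. We write $\tor^3=\R^3/\mathbb Z^3$, $|x|$ for the distance to the origin, $\langle u\rangle=\int_{\tor^3}u\,dx$, and $M_\alpha f=\int|v|^\alpha f\,dx\,dv$. With $M=M_0f$ and $J=\int vf\,dx\,dv$ we have $F_{CS}=\kappa(J-Mv)$. All our solutions have zero total momentum $J+\langle u\rangle$. Their characteristics $Z=(X,V)$ therefore solve
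\begin{equation}\label{char}
\dot X=V,\qquad \dot V=u(t,X)-\kappa\langle u\rangle-\gamma V,\qquad \gamma=1+\kappa M,
\end{equation}
and $e^{-3\gamma t}f$ is constant along them. We denote by $Z(s;t,z)$ the characteristic passing through $z$ at time $t$.

We use the Stokes solution operator
$$\cS G(t)=\int_0^te^{(t-s)\Delta}\mathbb PG(s)\,ds,$$
whose kernel $K$ is described in the Appendix.

The constants $c,C$ depend only on $\kappa$, and $A\simeq B$ means $cA\le B\le CA$. The symbol $\Lambda_n$ stands for any quantity bounded by $Cn^C$, and may change from line to line. We first fix a small $\eta>0$ and then a large integer $n_0$, and put $T=1/n_0$. The notation $o(\cdot)$ refers to $n\to\infty$ and is uniform in all other parameters.

\subsection{Weak formulation}

The following is the class of \cite{MPP} for $p=2$, with finite energy in place of compact support in $v$.

\begin{defi}\label{def}
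A pair $(f,u)$ is a strong solution of \eqref{sys} on $[0,T]$ if
\begin{enumerate}
\item[(i)] $0\le f\in L^\infty((0,T)\times\tor^3\times\R^3)$ and $M_0f+M_2f\in L^\infty(0,T)$;
\item[(ii)] $u\in L^\infty(0,T;W^{1,2})\cap L^2(0,T;W^{2,2})$ and $\partial_tu\in L^2(0,T;L^2)$;
\item[(iii)] the kinetic equation, with its initial datum, holds in the sense of distributions;
\item[(iv)] the fluid equations hold almost everywhere, and $u(0)=u_0$.
\end{enumerate}
\end{defi}

\subsection{Main result}

\begin{theo}\label{main}
Let $\kappa\ge0$ and $\epsilon>0$. There exist $T>0$ and $f_0\ge0$ with
$$\|f_0\|_\infty+M_0f_0+M_2f_0\le\epsilon,\qquad M_\alpha f_0<\infty\quad\text{for all }0\le\alpha<4,$$
such that \eqref{sys} has uncountably many strong solutions on $[0,T]$ with initial data $f_0$ and $u_0=0$. Each of them satisfies
$$u\in L^\infty(0,T;W^{1,q}(\tor^3))\ \text{ for all }q<\infty,\qquad M_\alpha f\in L^\infty(0,T)\ \text{ for all }0\le\alpha<4,$$
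and the energy equality
\begin{equation}\label{ee}
\frac12\frac d{dt}\big(\|u\|_2^2+M_2f\big)+\|\nabla u\|_2^2+\int|u-v|^2f\,dx\,dv+\kappa\big(M\,M_2f-|J|^2\big)=0.
\end{equation}
\end{theo}

\begin{rem}
These velocities are bounded, so they lie in every Ladyzhenskaya--Prodi--Serrin class. Given the drag force, the fluid equation has only one Leray solution. Given the force acting on the particles, the kinetic equation has only one bounded solution \cite{DL}. It is only the coupled problem that loses uniqueness.
\end{rem}

\begin{rem}
Large velocities are used only in the beams. If the beams are deleted and the external force $-\Delta\bar u$ is added, with $\bar u$ from \eqref{ubar}, the same proof gives non-uniqueness with a compactly supported $f_0$. That force belongs to $L^\infty(0,T;L^q)$ for every $q<3$.
\end{rem}

\begin{rem}
The proof uses the linearity of the stress and the constancy of $\psi$. It does not decide uniqueness in the exact setting of \cite{MPP}, where $p\ge\frac{11}5$ and $f_0$ has compact support.
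\end{rem}

\section{Existence of a reference solution}

For $n\ge n_0$ put
$$\ve_n=10^{-n},\quad \delta_n=n^{-8}\ve_n,\quad h_n=n^{-5},\quad L_n=e^{\sqrt n},\quad \ell_n=L_n\ve_n,\quad R_n=L_n\ve_n^{-1/4}.$$
Let $s_n$ be the midpoint of $I_n=(\frac1{n+1},\frac1n]$, and set
$$s_n'=s_n+n^2h_n,\qquad I_n'=[s_n-n^{-3},s_n'+n^{-3}].$$
The interval $I_n'$ lies at distance at least $cn^{-2}$ from the endpoints of $I_n$. Sums such as $\sum_{n\ge n_0}\Lambda_n/L_n$ and $\sum_{n\ge n_0}\Lambda_n\ve_nR_n$ are as small as we wish. We drop the index $n$ when this causes no confusion.

We fix $N>n_0$ and use only the stages $n_0\le n\le N$. No estimate will depend on $N$.

\subsection{The pulses}

Let $S_n$ be a mollification of the sawtooth $y-\lfloor y\rfloor-\frac12$ by an even kernel supported in $(-n^{-3},n^{-3})$. It is odd and $1$-periodic, and $S_n'=1$ at distance at least $n^{-3}$ from $\mathbb Z$. Let $\Sigma_n$ be its primitive vanishing at $0$. Take an even smooth cut-off $\phi$, equal to $1$ on the two balls $B(\pm e_3,\frac14)$ and supported in $B(\pm e_3,\frac12)$. Define
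$$\Psi_n=\delta^2\big(\Sigma_n(x_2/\delta)-\Sigma_n(x_1/\delta)\big)\phi(x/\ve),\qquad U_n=(\partial_2\Psi_n,-\partial_1\Psi_n,0).$$
The field $U_n$ is odd, divergence free, and supported in $\{\frac12\ve\le|x|\le\frac32\ve\}$. It satisfies $|\nabla^jU_n|\le\Lambda_n\ve^{1-j}$ for $j\le6$, and
\begin{equation}\label{saw}
U_n=\delta\big(S_n(x_2/\delta),S_n(x_1/\delta),0\big)\quad\text{on }B(\pm\ve e_3,\ve/4).
\end{equation}
With $0\le\varphi\in C_c^\infty(0,1)$ of integral $1$, put
\begin{equation}\label{ubar}
b_n(t)=2n^{17}\sum_{j=0}^{n^2-1}\varphi\big(n^{12}(t-s_n-jh_n)\big),\qquad \bar u=\sum_{n=n_0}^Nb_n(t)U_n(x).
\end{equation}
Each pulse of $b_n$ lasts $n^{-12}$ and has integral $2/h_n$.

We call $(r,M)$ \emph{admissible} if $M\in[0,1]$ and $r\in C([0,T];C^1(\tor^3))$ is divergence free with $\sup_t\|r\|_{C^1}\le\eta$. An admissible pair determines the field $u=\bar u+r$, with $|u|\le2\eta$, and the flow \eqref{char}.

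\begin{lem}\label{fast}
Let $R\ge R_{n_0}$. Let $Z,Z'$ be characteristics of admissible pairs $(r,M)$ and $(r',M)$, each having speed in $[R/2,3R]$ at some time. Put $w=r'-r$.
\begin{enumerate}
\item[(i)] $|V(t)-V(s)|\le CR|t-s|$ and $\int_0^T|X|^{-1/2}dt\le C$.
\item[(ii)] If $Z(0)=Z'(0)$, then $|Z(t)-Z'(t)|\le C\int_0^t\big(|w(s,X')|+|\langle w\rangle|\big)ds$.
\item[(iii)] If $r=r'$ and $X(t)=X'(t)$, then the lifts to $\R^3$ satisfy
$$|X(s)-X'(s)|\ge\tfrac12|t-s|\,|V(t)-V'(t)|.$$
\end{enumerate}
\end{lem}

\begin{proof}
The first bound follows from \eqref{char}. Since $T$ is small, one coordinate of $X$ is therefore monotone with speed at least $cR$. This gives the second bound. It also shows that $X$ spends time at most $C\varrho$ in $B(0,\varrho)$.

For $t\in I_n$ we have $|u(t,X)-u(t,X')|\le\omega(t)|X-X'|$, where
$$\omega=\eta+\Lambda_n\big(1_{|X|\le2\ve_n}+1_{|X'|\le2\ve_n}\big).$$
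Hence $\int_0^T\omega\le\eta T+\sum\Lambda_n\ve_n\le1$, and (ii) follows by Gronwall's lemma. In case (iii), Gronwall's lemma shows that $V-V'$ differs from its value at time $t$ by at most $CT|V(t)-V'(t)|$. It remains to integrate.
\end{proof}

\subsection{The beams}

We look for particles that exert approximately the force $-b_n\Delta U_n$. For a field $H$ on $\R^3$ let
$$\cN H(x)=\int_{S^2}\int_0^\infty\theta\,\big(\theta\cdot H(x+\varrho\theta)\big)\,d\varrho\,d\theta .$$
The symbol of $\cN$ is $\pi^2|k|^{-1}(I-k\otimes k/|k|^2)$. Thus $H^0=\pi^{-2}(-\Delta)^{3/2}U_n$, computed on $\R^3$, satisfies
$$\cN H^0=-\Delta U_n,\qquad |\nabla^jH^0|\le\Lambda_n\ve^{2-j}(\ve+|x|)^{-4}\quad(j=0,1).$$
Let $H$ be $H^0$ multiplied by a radial cut-off equal to $1$ on $B(0,\ell/2)$ and supported in $B(0,\ell)$. Then $\|H\|_1\le\Lambda_n\ve$ and
\begin{equation}\label{NH}
|\cN H+\Delta U_n|\le\Lambda_n\ve(\ell+|x|)^{-2}.
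\end{equation}
Let $H^{\rm per}$ be the periodization of $H$, and take $0\le\chi\in C_c^\infty(1,2)$ with $\int\chi(\varrho)\varrho^2d\varrho=1$. For an admissible pair we define the $n$-th \emph{beam} by
\begin{align*}
\sigma_n(s,x,v)&=b_n(s)R^{-3}\chi(|v|/R)\big(H^{\rm per}(x)\cdot v/|v|\big)_+,\\
g_n[r,M](t,z)&=e^{3\gamma t}\min\Big\{L^{-2},\int_0^Te^{-3\gamma s}\sigma_n\big(s,Z(s;t,z)\big)\,ds\Big\}.
\end{align*}
The minimum is constant along characteristics, so $g_n$ solves the kinetic equation with the flow \eqref{char}. It is Lipschitz, bounded by $CL^{-2}$, and supported in $R/2\le|v|\le3R$.

\begin{lem}\label{beam}
For every admissible pair,
\begin{align}
\int|v|g_n\,dv&\le\Lambda_n\ve\big(R+1_{I_n'}(t)(\ve+|x|)^{-2}\big),\label{b1}\\
\Big|\int(v-u)g_n\,dv+b_n\Delta U_n\Big|&\le\Lambda_n\ve\big(R+(\ell+|x|)^{-2}\big).\label{b2}
\end{align}
In particular $M_\alpha g_n\le C_\alpha\Lambda_n\ve R^\alpha$.
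\end{lem}

\begin{proof}
Fix $t,x,s$. By Lemma \ref{fast}, the map $v\mapsto X(s;t,x,v)\in\R^3$ is injective on $R/2\le|v|\le3R$, with Jacobian at least $|t-s|^3/8$ in modulus. Moreover $|X(s)-x|\simeq R|t-s|$. We change variables and then integrate in $s$. For every $\varrho\ge0$ this gives
\begin{equation}\label{far}
\iint_{|s-t|\ge\varrho/R}|v|\,\sigma_n(s,Z(s))\,ds\,dv\le\Lambda_n\int_{c\varrho\le|y-x|\le CR}\frac{|H^{\rm per}(y)|}{|x-y|^2}\,dy .
\end{equation}
The periodic copies of $H$ other than the nearest one contribute at most $\Lambda_n\ve R$. The nearest copy contributes at most $\Lambda_n\ve(\ve+|x|)^{-2}$. It contributes at most $\Lambda_n\ve(\ell+|x|)^{-2}$ if $\varrho=\ell$, and nothing if $\varrho=n^{-3}R$. The last choice loses nothing when $t\notin I_n'$. This proves \eqref{b1}.

To prove \eqref{b2}, consider
$$g^{\rm near}=\int_{|s-t|\le\ell/R}e^{3\gamma(t-s)}\sigma_n(s,Z(s))\,ds\le\Lambda_n\ve^{-2}R^{-4}\ell=\Lambda_nL^{-3}\le L^{-2}.$$
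This part lies below the truncation level. Hence $g_n-g^{\rm near}$ is nonnegative and bounded by the integral over $|s-t|\ge\ell/R$. By \eqref{far}, its contribution to \eqref{b2} has the required size. So has $u\int g_n\,dv$, by \eqref{b1} and $L^2\le R$.

For $|s-t|\le\ell/R$ we have
$$|V(s)-v|\le C\ell,\qquad |X(s)-x-(s-t)v|\le C\ell^2/R.$$
Replacing the integrand of $g^{\rm near}$ by $\sigma_n(t,x+(s-t)v,v)$ therefore changes it by at most $\Lambda_n\ve^{-2}R^{-4}$, and only for $|x|\le C\ell$. The resulting change in $\int vg^{\rm near}dv$ is at most $\Lambda_n\ell\ve^{-2}R^{-1}\le\Lambda_n\ve\ell^{-2}$.

We now extend the integral to all $s\in\R$, with $H$ in place of $H^{\rm per}$. This costs $\Lambda_n\ve(\ell+|x|)^{-2}$ and leaves
$$b_n(t)\int_{S^2}\int_\R\theta\,\big(\theta\cdot H(x+\varrho\theta)\big)_+\,d\varrho\,d\theta=b_n(t)\,\cN H(x).$$
The equality follows from the symmetry $(\theta,\varrho)\mapsto(-\theta,-\varrho)$. Together with \eqref{NH}, it yields \eqref{b2}.
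\end{proof}

\subsection{The clouds}

Let $0\le\Theta\le1$ be smooth, not identically zero, invariant under $z\mapsto-z$, and supported in $B(\pm e_3,\frac1{10})\times B(0,1)$. Let $0\le\vartheta_n\le1$ be smooth, even and $1$-periodic, vanishing within distance $3n^{-3}$ of $\mathbb Z$ and equal to $1$ beyond distance $4n^{-3}$.

Given an admissible pair with $r$ odd, the $n$-th \emph{cloud} is the solution of the kinetic equation, with the flow \eqref{char}, whose initial datum is
$$f_0^n(z)=\ve^{10}\,\Theta(z/\ve)\prod_{j=0}^{n^2-1}\prod_{i=1}^2\vartheta_n\big(X_i(s_n+jh_n;0,z)/\delta\big).$$
We denote its mass by $\mu_n$, and put $A=e_1\otimes e_2+e_2\otimes e_1$.

\begin{lem}\label{cloud}
The particles of the $n$-th cloud satisfy
\begin{equation}\label{conf}
|V|\le2\ve,\qquad |X(t)-X(0)|\le2\ve t,\qquad \int_0^{1/n}|V-u(t,X)|\,dt\le C\ve/n .
\end{equation}
In particular they stay in $B(\pm\ve e_3,\ve/5)$. Moreover $\mu_n\simeq\ve^{16}$, and whenever $b_n(t)\ne0$,
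\begin{equation}\label{lin}
U_n(X+\xi)-U_n(X)=A\xi\qquad\text{for }|\xi|\le\ve^{10}.
\end{equation}
\end{lem}

\begin{proof}
Consider any characteristic starting in the support of $\Theta(\cdot/\ve)$. While it stays in $B(\pm\ve e_3,\ve/5)$, it meets no $U_m$ with $m\ne n$. Since $r$ is odd, we have $\langle u\rangle=0$ and $|r(t,X)|\le2\eta\ve$. By \eqref{saw}, the total impulse of the pulses is at most $Cn^2\delta/h=C\ve/n$. A continuity argument gives \eqref{conf}.

Without the factors $\vartheta_n$, the cloud would have mass $c\ve^{16}$. Its spatial density would be at most $C\ve^{13}$ at all times, with support in $B(0,2\ve)$. Each of the $2n^2$ factors differs from $1$ on a part of this ball of volume at most $Cn^{-3}\ve^3$. Together they remove mass at most $C\ve^{16}/n$.

Finally, during a pulse a particle moves by at most $2\ve n^{-12}=2n^{-4}\delta$. Thus $X_i/\delta$ stays at distance at least $2n^{-3}$ from $\mathbb Z$ for $i=1,2$, and \eqref{saw} gives \eqref{lin}.
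\end{proof}

\subsection{The fixed point}

\begin{prop}\label{base}
There is an admissible pair $(r,M)$, with $r$ odd, such that $u=\bar u+r$ and the sum $f$ of its beams and clouds solve \eqref{sys} with $u_0=0$.
\end{prop}

\begin{proof}
Given an admissible pair with $r$ odd, form $f$ and put
$$\cR=\int(v-u)f\,dv-\partial_t\bar u+\Delta\bar u-(u\cdot\nabla)u .$$
The fluid equation is equivalent to $r=\cS\cR$. The $n$-th cloud exerts a force bounded by $C\ve_n^{10}$. Also $|\partial_tb_nU_n|\le\Lambda_n\ve_n$ and $|b_n\nabla U_n|\le\Lambda_n1_{|x|\le2\ve_n}$. Thus \eqref{b2} gives
\begin{equation}\label{res}
|\cR|\le C\eta^2+\sum_n\Lambda_n\ve_n\big(R_n+(\ell_n+|x|)^{-2}\big).
\end{equation}
By \eqref{K1} and \eqref{K3},
\begin{equation}\label{half}
\sup_t\|\cS\cR\|_{C^1}\le C\eta^2+\sum_n\Lambda_n(\ve_nR_n+L_n^{-1})\le\eta/2 .
\end{equation}
The function $f$ is invariant under $z\mapsto-z$, so $J=0$ and $\cS\cR$ is odd. Also $M_0f\le1$.

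Hence $(r,M)\mapsto(\cS\cR,M_0f)$ maps the closed convex set of admissible pairs with $r$ odd into itself. The map is continuous, because the flow depends continuously on $(r,M)$. It is compact, because for fixed $N$ the function $\cR$ is uniformly bounded, so that $\cS\cR$ and its gradient are uniformly H\"older continuous. Schauder's theorem provides a fixed point.
\end{proof}

\section{Non-uniqueness of solutions}

\subsection{Perturbed solutions}

Let $(f,u)$ be given by Proposition \ref{base}, and put $e=(e_1+e_2)/\sqrt2$. For $\beta\ge0$ we define $(f',u')$ as follows. It equals $(f,u)$ before time $s_N$. At time $s_N$ the $N$-th cloud is translated in space by $\beta e$. Afterwards it is the solution of \eqref{sys} given by Lemma \ref{local}. The translation changes neither the mass nor the total momentum.

Each particle keeps its family (a beam or a cloud) and its label $z=Z(0)$. We write
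$$w=u'-u,\qquad \xi=X'-X,\qquad \zeta=V'-V,\qquad a=\zeta-u'(t,X')+u(t,X).$$
Let $\ve(t)=\ve_k$ for $t\in I_k$. We measure the perturbation by
\begin{align*}
P(t)&=\sup_{s\le t}\sup_x\,(\ve(s)+|x|)^{1/2}|w(s,x)|,\\
D_n(t)&=\sup_{z\in{\rm supp}f_0^n}\Big(\sup_{s\le t}(|\xi|+|\zeta|)+\int_0^t|a|\,ds\Big).
\end{align*}
Put $d_n=D_n(s_n')$ and $q_n=\mu_nd_n$ for $n\le N$, and $q_n=0$ for $n>N$.

We call $\beta$ \emph{tame} if $(f',u')$ exists on $[0,T]$, the pair $(r',M)$ with $r'=u'-\bar u$ is admissible, and
\begin{equation}\label{tame}
P(1/n)+D_n(1/n)\le\ve_n^{10}\qquad(n_0\le n\le N).
\end{equation}
Until Section \ref{end} we assume that $\beta>0$ is tame.

\emph{The beams.} Lemma \ref{fast} shows that all beam particles satisfy
\begin{equation}\label{bd}
|\xi|+|\zeta|\le CP(t).
\end{equation}
The function $\sigma_n$ has Lipschitz constant at most $\Lambda_n\ve_n^{-3}$ in $z$ and vanishes for $s>1/n$. Hence the initial data of $g_n[r,M]$ and $g_n[r',M]$ differ by at most $\Lambda_n\ve_n^7$. The perturbed beam thus differs from $g_n[r',M]$ by at most $\ve_n^6$ at all times, and it satisfies \eqref{b1} and \eqref{b2}. Consequently \eqref{res} and \eqref{half} hold for the perturbed solution, and
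\begin{equation}\label{strict}
\sup_t\|r'\|_{C^1}\le\eta/2 .
\end{equation}

\emph{The clouds.} For the $m$-th cloud we have $|w(t,X')|\le C\ve_m^{-1/2}P(t)$. If $t\le1/m$ this holds because $|X'|\simeq\ve_m$, and later because $\ve(t)\ge\ve_m$. As long as the particles meet no pulse,
\begin{equation}\label{idle}
|a|+|\dot\zeta|\le C\big(|\xi|+|\zeta|+\ve_m^{-1/2}P\big).
\end{equation}
They do not meet the pulses of any stage $k\ne m$. For $k>m$ this follows from \eqref{tame}. For $k<m$, a continuity argument with \eqref{tame} and \eqref{idle} gives $|\xi|+|\zeta|\le C\ve_k^9$ on $I_k$, so that $|X'|\le\ve_k/5$ there. Hence \eqref{idle} holds for all $t\notin[s_m,s_m']$, and Gronwall's lemma yields
\begin{equation}\label{Dm}
\begin{aligned}
D_m(t)&\le C\ve_m^{-1/2}P(t)&&\text{if }t\le s_m,\ m<N,\\
D_m(t)&\le C\big(d_m+\ve_m^{-1/2}P(t)\big)&&\text{for all }t.
\end{aligned}
\end{equation}
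At all times, $|a|\le\Lambda_m(D_m+\ve_m^{-1/2}P)$ and $|V-u(t,X)|\le\Lambda_m\ve_m$.

\subsection{The response of the fluid}

The field $w$ is the sum of $-\cS\dv(u\otimes w+w\otimes u')$ and of one contribution from each family. A family with initial density $g_0$ contributes
\begin{equation}\label{rep}
\int_0^t\!\!\int\Big[K(t-s,x-X')\,a+\big(K(t-s,x-X')-K(t-s,x-X)\big)\big(V-u(s,X)\big)\Big]g_0\,dz\,ds .
\end{equation}
Let $w_m$ be the contribution of the $m$-th cloud. When $n$ is fixed, $w^\sharp$ denotes the part of $w_{n+1}$ coming from $s\in[s_{n+1},s_{n+1}']$. For $n=N$ we put $w_{n+1}=w^\sharp=0$.

\begin{lem}\label{resp}
Suppose that $q_{m+1}\le\ve_m^{40}q_m$ for all $m>n$. Then for $t\le1/n$,
\begin{equation}\label{r1}
P(t)\le\Lambda_n\ve_n^{-1/2}\big(q_{n+1}+\mu_nD_n(t)\big).
\end{equation}
On the shell $\ve_n/2\le|x|\le2\ve_n$ we have, for such $t$,
\begin{equation}\label{r2}
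|w-w^\sharp|+P(t)\le Cq_{n+1}/\ve_n+\ve_nD_n(t).
\end{equation}
Along any curve $x(t)$ in this shell,
\begin{equation}\label{r3}
\int_0^{1/n}|w^\sharp(t,x(t))|\,dt\le Cq_{n+1}/\ve_n .
\end{equation}
\end{lem}

\begin{proof}
Let $t\in I_k$ with $k\ge n$. We estimate \eqref{rep} by means of \eqref{K1}--\eqref{K3}. Since $|w|\le P|x|^{-1/2}$ and $|u|,|u'|\le2\eta$, the convective term is at most $C\eta P$.

\emph{Beams.} By \eqref{bd} and \eqref{tame} we have $|\xi|\le CP$ and $|a|\le CP(\ve(s)+|X'|)^{-1/2}$. By \eqref{b1}, the spatial density of $|v|$ in all beams together, perturbed or not, is at most
$$\eta+\sum_m1_{I_m'}(s)\,\Lambda_m\ve_m(\ve_m+|y|)^{-2}.$$
The constant $\eta$ contributes $C\eta P$. For $m>k$ we have $t-s\ge cm^{-2}$, so the kernels are at most $Cm^4$ and the contribution is at most $\Lambda_m\ve_mP$. The term $m=k$ contributes at most $\Lambda_k\big(\ve_k^{1/2}+\ve_k/(\ve_k+|x|)\big)P$.

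\emph{Clouds with $m\notin\{n,n+1\}$.} The spatial densities of the $m$-th cloud, perturbed or not, are at most $C\ve_m^{10}$. Hence
$$|w_m|\le\Lambda_m\ve_m^{10}\big(D_m+\ve_m^{-1/2}P\big).$$
By \eqref{Dm}, the sum over $m<n$ is at most $\eta P$. The sum over $m\ge n+2$ is at most
$$\eta P+\sum_{m\ge n+2}\Lambda_m\ve_m^{-6}q_m\le\eta P+q_{n+1}.$$
Altogether,
\begin{equation}\label{rest}
|w-w_n-w_{n+1}|\le q_{n+1}+\Big(C\eta+\frac{\Lambda_k\ve_k}{\ve_k+|x|}\Big)P .
\end{equation}

\emph{Clouds with $m\in\{n,n+1\}$.} Their positions and velocities are $O(\ve_n)$. Their spatial densities are therefore at most $C\mu_m\ve_n^{-3}$, with support in $B(0,2\ve_n)$. This gives
\begin{equation}\label{two}
|w_m|\le\frac{\Lambda_n\mu_m\big(D_m+\ve_n^{-1/2}P\big)}{\ve_n+|x|}.
\end{equation}
By \eqref{Dm} we also have $\mu_{n+1}D_{n+1}\le Cq_{n+1}+C\ve_n^{15}P$.

Multiply \eqref{rest} and \eqref{two} by $(\ve_k+|x|)^{1/2}$ and take the supremum over $x$ and over times up to $t$. The terms containing $P$ sum to at most $P/2$, which proves \eqref{r1}.

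On the shell, \eqref{r1}, \eqref{rest} and \eqref{two} give
$$|w-w_{n+1}|+P\le\Lambda_n\ve_n^{-1/2}q_{n+1}+\Lambda_n\ve_n^{15}D_n .$$
The cloud $n+1$ lies at distance at least $c\ve_n$ from the shell. Outside $[s_{n+1},s_{n+1}']$ it satisfies \eqref{idle} and $|V-u|\le C\ve_n$. Hence
$$|w_{n+1}-w^\sharp|\le C\ve_n^{-1}\mu_{n+1}\big(D_{n+1}+\ve_n^{-1/2}P\big),$$
and \eqref{r2} follows.

For \eqref{r3}, integrate \eqref{rep} in $t$ first. Its first term gives at most $Cq_{n+1}/\ve_n$. By \eqref{conf}, its second term gives at most
\begin{equation}\label{dip}
C\ve_n^{-2}\mu_{n+1}\sup_z\int_{s_{n+1}}^{s_{n+1}'}|V-u|\,|\xi|\,ds\le\frac{Cq_{n+1}}{n\ve_n}.
\end{equation}
This completes the proof.
\end{proof}

\subsection{The cascade}

\begin{prop}\label{casc}
If $\beta>0$ is tame, then $q_{n+1}\le\ve_n^{40}q_n$ for $n_0\le n\le N$.
\end{prop}

\begin{proof}
For the particles of the $n$-th cloud put $Y=(Y_1,Y_2)=(\xi/h_n,\zeta)$. We prove the claim by downward induction, together with the following statement.

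\medskip\noindent
$(H_n)$ \emph{There are $y_n>0$ and one choice of sign such that all particles of the $n$-th cloud satisfy}
$$|Y(s_n)|\le y_n,\qquad \pm e\cdot Y_1(s_n)\ge y_n/4,$$
\emph{and $D_n(s_n)+q_{n+1}/\ve_n\le y_n/n$.}
\medskip

The statement $(H_N)$ holds with $y_N=\beta/h_N$.

\medskip
\emph{Step 1: amplification.} Assume $(H_n)$, and the claim for all larger indices. By \eqref{lin} and \eqref{r2}, on $[s_n,s_n']$ we have
\begin{equation}\label{ode}
\dot Y_1=Y_2/h,\qquad \dot Y_2=hb_nAY_1+\mathcal E,\qquad |\mathcal E|\le|w^\sharp(t,X')|+C\big(|Y|+y_n/n+\ve D_n\big).
\end{equation}

Let $\Phi(t,s)$ be the propagator of \eqref{ode} with $\mathcal E=0$. The coefficients have period $h$, and a pulse takes up the fraction $n^{-7}$ of each period. On the eigenspace of $A$ with eigenvalue $\nu\in\{1,0,-1\}$, the monodromy matrix therefore tends, as $n\to\infty$, to
$$\begin{pmatrix}1+2\nu&1\\2\nu&1\end{pmatrix}.$$
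For $\nu=0$ and $\nu=-1$ the eigenvalues of this matrix have modulus one. The value $\nu=1$ corresponds to the direction $e$, and there the matrix has positive entries and eigenvalues $2\pm\sqrt3$. So the monodromy has a simple dominant eigenvalue $\lambda_n\ge3$. With $\Gamma(t)=\lambda_n^{(t-s_n)/h}$ we obtain
\begin{gather*}
\|\Phi(t,s)\|\le C\,\Gamma(t)/\Gamma(s),\\
\Phi(s_n',s_n)Y=\lambda_n^{n^2}\Big[(c_1\,e\cdot Y_1+c_2\,e\cdot Y_2)(c_3e,c_4e)+o(|Y|)\Big],
\end{gather*}
where $c_1,\dots,c_4$ are positive absolute constants.

Let $Q$ be the supremum of $|Y|/\Gamma$ over the cloud and over $[s_n,s_n']$. Then $Q\ge y_n/4$. Summing a geometric series over the pulses gives $\int_{s_n}^tb_n|\xi|\,ds\le CQ\Gamma(t)$. With \eqref{r2} and \eqref{r3}, this yields $D_n(t)\le CQ\Gamma(t)$. Duhamel's formula and \eqref{r3} now give
$$|Y(t)-\Phi(t,s_n)Y(s_n)|\le C\Gamma(t)\big(n^{-3}Q+y_n/n\big).$$
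Hence $Q\le Cy_n$. Since $|Y_2(s_n)|\le y_n/n$, we conclude that
\begin{equation}\label{amp}
d_n\simeq\lambda_n^{n^2}y_n,\qquad \zeta(s_n')=\pm\theta(z)e+o(d_n),\qquad \theta(z)\simeq d_n .
\end{equation}
The factor $\lambda_n^{n^2}\ge3^{n^2}$ exceeds every fixed power of $1/\ve_n$. Therefore $(H_n)$ implies
\begin{equation}\label{gain}
q_{n+1}+\mu_nD_n(s_n)\le\ve_n^{40}q_n ,
\end{equation}
which contains the claim for the index $n$.

\medskip
\emph{Step 2: transmission.} Assume \eqref{amp} and \eqref{gain} for the index $n+1$, and the claim for all indices above $n$. We prove $(H_n)$. Write $q=q_{n+1}$ and $\ve=\ve_n$.

By \eqref{Dm}, \eqref{gain}, and \eqref{r1} for the index $n+1$, we have $D_n(s_{n+1})\le q$. On $[s_{n+1},s_n]$, an interval of length $O(n^{-2})$, the $n$-th cloud meets no pulse. So \eqref{char}, \eqref{r2} and \eqref{r3} give on this interval
\begin{equation}\label{listen}
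D_n(t)\le Cq/\ve,\qquad \zeta(t)=\int_0^tw^\sharp(t',X'(t'))\,dt'+o(q/\ve).
\end{equation}

We now compute the integral. By \eqref{char}, every particle satisfies $a=-\dot\zeta-\kappa\langle w\rangle-\kappa M\zeta$. Also $P(s_{n+1}')=o(d_{n+1})$ by \eqref{r1}. Thus \eqref{amp} and \eqref{gain} show that in the cloud $n+1$,
$$\int_{s_{n+1}}^{s_{n+1}'}a\,ds=\mp\theta e+o(d_{n+1}).$$

Take a particle of the cloud $n$ starting at $x$, and a particle of the cloud $n+1$ starting at $\tilde x$, with perturbed path $\tilde X'$. Then
$$0.79\,\ve\le|x-\tilde x|\le1.21\,\ve .$$
Up to time $1/n$ both particles move by $O(\ve/n)$. For $s\le s_{n+1}'$ and $s_{n+1}'+\ve\le t\le s_n$, the bounds \eqref{K1} and \eqref{K4} therefore give
$$\int_s^tK\big(t'-s,X'(t')-\tilde X'(s)\big)\,dt'=E(x-\tilde x)+o(1/\ve),$$
where $E$ is the Stokeslet. Insert this into \eqref{rep}, and bound the second term of \eqref{rep} by \eqref{dip}. For these $t$ we get
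$$\zeta(t)=\mp W(x)+o(q/\ve),\qquad W(x)=\int\theta(\tilde z)\,E(x-\tilde x)e\;f_0^{n+1}(\tilde z)\,d\tilde z .$$

Let $\bar q=\int\theta f_0^{n+1}d\tilde z$, so that $\bar q\simeq q$. Since $|E(y)e|\le1/(4\pi|y|)$ and $e\cdot E(y)e\ge1/(8\pi|y|)$,
\begin{equation}\label{W}
|W|\le\frac{\bar q}{3.16\,\pi\ve},\qquad e\cdot W\ge\frac{\bar q}{9.68\,\pi\ve}.
\end{equation}
The ratio of these two bounds does not involve the constants in \eqref{amp}. This is why nothing deteriorates along the induction.

Finally, integrate $\dot\xi=\zeta$. By \eqref{listen}, the times before $s_{n+1}'+\ve$ contribute $O(n^{-3}q/\ve)$, whereas $s_n-s_{n+1}'\simeq n^{-2}$. Hence
$$\xi(s_n)=(s_n-s_{n+1}')\big(\mp W(x)+o(q/\ve)\big).$$
By \eqref{listen} and \eqref{W}, the statement $(H_n)$ holds with
$$y_n=\frac{(s_n-s_{n+1}')\,\bar q}{3\pi\ve h_n}\simeq\frac{n^3q}{\ve}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

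\emph{Step 1: the size of the perturbation.} Let $\mathcal A$ be the set of tame $\beta\ge0$ for which $d_{n_0}\le\ve_{n_0}^{20}$. It is bounded and contains $0$. By Lemma \ref{local} it is closed.

For $\beta\in\mathcal A$, Proposition \ref{casc} gives $d_{n+1}\le C\ve_n^{40}d_n$. Hence $d_n\le\ve_n^{20}$ for all $n$. Then \eqref{Dm} and \eqref{r1} give
$$P(1/n)+D_n(1/n)\le C\ve_n^{20}.$$
Together with \eqref{strict}, this shows that the inequalities defining tameness are strict. By continuous dependence, every $\beta\in\mathcal A$ with $d_{n_0}<\ve_{n_0}^{20}$ is an interior point of $\mathcal A$ in $[0,\infty)$. So $\mathcal A$ contains an interval $[0,\beta_N]$, and $d_{n_0}=\ve_{n_0}^{20}$ at $\beta=\beta_N$.

The cloud $n_0$ is not translated, and it meets only its own pulses. Gronwall's lemma therefore gives $d_{n_0}\le C(n_0)\sup_{t,x}|w|$. Thus there is $c_*>0$, \emph{independent of $N$}, such that $\sup|w|\ge c_*$ at $\beta=\beta_N$. By continuity, for each $\varsigma\in[0,c_*]$ there is a tame $\beta$ with
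\begin{equation}\label{dist}
\sup_{[0,T]\times\tor^3}|u'-u|=\varsigma .
\end{equation}

\emph{Step 2: the limit $N\to\infty$.} The following bounds are uniform in $N$ and in tame $\beta$. By \eqref{res}, the residual $\cR$ is bounded in $L^\infty(0,T;L^2)$. So $r$ and $r'$ are bounded in
$$L^2(0,T;W^{2,2})\cap W^{1,2}(0,T;L^2)\cap L^\infty(0,T;W^{1,\infty}),$$
and they are precompact in $C([0,T]\times\tor^3)$. The series \eqref{ubar} converges uniformly and in the spaces of Definition \ref{def}(ii). It also converges in $L^\infty(0,T;W^{1,q})$ for every $q<\infty$, because
$$\|b_n\nabla U_n\|_q\le\Lambda_n\ve_n^{3/q},\qquad \|b_n\nabla^2U_n\|_2\le\Lambda_n\ve_n^{1/2}.$$
For both $f$ and $f'$ we have
$$\|f\|_\infty\le C\sum_{n\ge n_0}\big(L_n^{-2}+\ve_n^{10}\big),\qquad M_\alpha f\le C_\alpha\sum_{n\ge n_0}\Lambda_nL_n^\alpha\ve_n^{1-\alpha/4}.$$
These sums converge for $0\le\alpha<4$, and they are small when $n_0$ is large.

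Choose a subsequence along which the reference velocities converge uniformly to some $u$, and the initial densities converge weakly-$*$ to some $f_0$. Then $f_0$ has the properties stated in the theorem.

Fix $\varsigma\in[0,c_*]$ and take the perturbed solutions satisfying \eqref{dist}. Along a further subsequence, $u'$ converges uniformly to some $u^\varsigma$, and $f'$ converges weakly-$*$ to some $f^\varsigma$. The uniform bound on $M_3f'$ lets us pass to the limit in $M$, in $J$ and in the drag force. The translation at time $s_N$ leaves an error $O(\mu_N)$ in the weak form of the kinetic equation, and this error tends to zero. Hence $(f^\varsigma,u^\varsigma)$ is a strong solution with initial data $(f_0,0)$ and with the stated regularity.

Since $u^\varsigma$ is bounded and $M_3f^\varsigma$ is bounded in time, we may test the kinetic equation with truncations of $|v|^2$ and the fluid equation with $u^\varsigma$. This gives \eqref{ee}.

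Finally, $\sup|u^\varsigma-u|=\varsigma$. So different values of $\varsigma$ give different solutions. \qed

\appendix
\section{Appendix}

Let $K(t,x)$ be the kernel of $e^{t\Delta}\mathbb P$ on $\tor^3$, and put $k_j(t,x)=(|x|+\sqrt t)^{-j}$. For $0<t\le1$, on the unit cube centred at the origin, $K$ differs from the Oseen tensor of $\R^3$ by a function that is bounded together with its gradient. The classical estimates of the Oseen tensor therefore give
\begin{gather}
|K|\le Ck_3,\qquad |\nabla K|\le Ck_4,\label{K1}\\
|K(t,x)-K(t,x')|\le C|x-x'|\big(k_4(t,x)+k_4(t,x')\big).\label{K2}
\end{gather}
To obtain \eqref{K2}, use the mean value theorem if $2|x-x'|\le|x|+\sqrt t$, and the first bound of \eqref{K1} otherwise. We also use the elementary inequalities
\begin{equation}\label{K3}
\int_0^1k_j(t,x)\,dt\le C|x|^{2-j}\quad(j=3,4),\qquad \int_{\tor^3}\frac{dy}{(\varrho+|y|)^2|x-y|^2}\le\frac C{\varrho+|x|}.
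\end{equation}
The integral of the Oseen tensor over $t\in(0,\infty)$ is the Stokeslet. So for $0<|x|\le\frac14$ and $0<t\le1$,
\begin{equation}\label{K4}
\int_0^tK(s,x)\,ds=E(x)+O(t^{-1/2}),\qquad E(x)=\frac1{8\pi|x|}\Big(I+\frac{x\otimes x}{|x|^2}\Big).
\end{equation}

\begin{lem}\label{local}
Let $f(t_0)\ge0$ be Lipschitz and compactly supported, let $u(t_0)\in C^1(\tor^3)$ be divergence free, and let the total momentum vanish. Then \eqref{sys} has a unique local solution with $u\in C_tC^1_x$ and with $f$ transported by \eqref{char}. It continues as long as $\|u\|_{C^1}$ stays bounded. The velocity, in $C_tC^1_x$, and the characteristics depend continuously on $f(t_0)$ in the uniform norm, among data with bounded Lipschitz constants and supports.
\end{lem}

\begin{proof}
On bounded subsets of $C_tC^1_x$, the flow \eqref{char} keeps $f$ Lipschitz and compactly supported. Hence $\int(v-u)f\,dv-(u\cdot\nabla)u$ is a locally Lipschitz function of $u$ and $f(t_0)$, with values in $L^\infty$. By \eqref{K1}, the Stokes operator started at time $t_0$ maps $L^\infty$ into $C_tC^1_x$ with norm at most $C\sqrt{t-t_0}$. The contraction principle gives all the assertions. The fixed point solves \eqref{sys}, because $\frac d{dt}(J+\langle u\rangle)=-\kappa M(J+\langle u\rangle)$ and so the total momentum remains zero.
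\end{proof}

\end{document}
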